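# Kostka functions of finite level

Claude

*Autonomous unpublished manuscript*

Lascoux, Leclerc and Thibon attached to a partition $\mu$ a sequence of symmetric functions $H^{(k)}_\mu$ leading from the Schur function to the Hall–Littlewood function. They conjectured that the Schur coefficients increase with $k$. We prove this conjecture, also for skew shapes and with an arbitrary Kazhdan–Lusztig element in place of the Schur function. For straight shapes, the inequalities lift to inclusions of submodules in the cohomology of a Springer fiber. From this we deduce the Feigin–Loktev conjecture on fusion products for the most even decomposition of any dominant weight of $\mathfrak{gl}_M$ into any number of summands.

## 1. Introduction

In [LLT], Lascoux, Leclerc and Thibon introduced the functions

$$H^{(k)}_\mu(X;t):=\sum_T t^{\operatorname{spin}(T)}X^T=\sum_\lambda K^{(k)}_{\lambda\mu}(t)\,s_\lambda(X),\tag{1.1}$$

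where $T$ runs through the semistandard $k$-ribbon tableaux of shape $k\mu$. For $k=1$ this is $s_\mu$. For $k\ge l(\mu)$ the coefficients are the Kostka–Foulkes polynomials. They conjectured that the coefficients lie in $\mathbb N[t]$ and that

$$K^{(k+1)}_{\lambda\mu}(t)-K^{(k)}_{\lambda\mu}(t)\in\mathbb N[t].\tag{1.2}$$

Positivity was established by Leclerc–Thibon [LT] and Kashiwara–Tanisaki [KT], and for skew shapes by Grojnowski–Haiman [GH]. Lam, Postnikov and Pylyavskyy [LPP] proved the specialization of (1.2) at $t=1$. To our knowledge, (1.2) itself has remained open. Its proof is our first main result (Theorem 7.1).

Our starting point is Knop's treatment [Kn] of Kostka functions as scalar products with Kazhdan–Lusztig elements in the parabolic module of the affine Hecke algebra. We attach a similar scalar product to every point $\gamma$ of the dominant chamber. It yields $K^{(k)}_{\lambda\mu}$ for $\gamma=-(1,\dots,n)/k$. Then we pass from level $k$ to level $k+1$ in $n$ steps. By a theorem of [GH], each step reduces to comparing two diagonal entries of a Temperley–Lieb diagram. These entries are either equal or the first one is zero.

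Temperley–Lieb immanants [RS] are also the tool of [LPP], and McNulty [Mc] has combined them with the theorem of [GH] in a different problem. The new ingredient is a path along which the powers of $t$ match.

The second main result concerns the fusion products of Feigin and Loktev [FL]. These are graded modules over a current algebra, built from simple modules placed at distinct points $z_1,\dots,z_k$. They are conjectured not to depend on the points. This is known for $\mathfrak{sl}_2$, for fundamental and Kirillov–Reshetikhin modules [CL], [DK], [Na], and for various families related to Demazure modules (see, e.g., [DFF]). Let $\nu$ be any partition with at most $M$ parts, and write $\nu=\nu^1+\dots+\nu^k$ with

$$\nu^c_j:=\lfloor(\nu_j+k-c)/k\rfloor.\tag{1.3}$$

This is the maximal decomposition in the sense of Chari–Fourier–Sagaki [CFS], and its summands are in general not rectangular. We show that the fusion product of the $\mathfrak{gl}_M$-modules $V(\nu^c)$ is independent of the points, that its graded multiplicities are the $K^{(k)}_{\lambda\nu'}(t)$, and that it is a quotient of the fusion product for $k+1$ (Theorem 9.1).

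Macdonald's second parameter plays no role here: in the notation of [Kn] we are at $q=0$.

## 2. The affine Hecke algebra

Fix $n\ge2$. Let $W$ be the group of bijections $w$ of $\mathbb Z$ with $w(i+n)=w(i)+n$. It is generated by the simple reflections $s_j=(j\ \,j{+}1)$, $j\in\mathbb Z/n$, and by $\omega:i\mapsto i+1$. We have $s_jw>w$ if and only if $w^{-1}(j)<w^{-1}(j+1)$. Let $W_f=S_n$, with longest element $w_0$. For $\mu\in\mathbb Z^n$ define $t_\mu\in W$ by $t_\mu(a)=a+n\mu_a$ for $1\le a\le n$.

Put $\mathcal L:=\mathbb Z[v^{\pm1}]$, $\mathcal L_+:=\mathbb N[v^{\pm1}]$ and $t:=v^2$. The Hecke algebra $\mathcal H$ has the standard basis $H_w$, with $(H_j+v)(H_j-v^{-1})=0$. Its Kazhdan–Lusztig basis $\underline H_w$ is normalized as in [So], so that $\underline H_j=H_j+v$. For a finite standard parabolic subgroup $W_J$, the character $\operatorname{sgn}:H_j\mapsto-v$ of $\mathcal H_J$ kills every $\underline H_y$ with $y\ne1$.

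The parabolic module is $\mathcal M:=\mathcal H\otimes_{\mathcal H_f}\mathcal L(v^{-1})$. A coset $gW_f$ is determined by the *configuration* $P=g(\{1,\dots,n\})$, which is a system of representatives modulo $n$. Put $M_P:=H_g\otimes1$, where $g$ is shortest in its coset. Then $\omega M_P=M_{P+1}$. If $p\equiv j$ and $p'\equiv j+1$ are elements of $P$, then

$$H_jM_P=\begin{cases}M_{s_jP}&\text{if }p>p',\\ v^{-1}M_P&\text{if }p'=p+1,\\ M_{s_jP}+(v^{-1}-v)M_P&\text{if }p'>p+1.\end{cases}\tag{2.1}$$

We embed $\mathcal M$ into $\mathcal H$ by $h\otimes1\mapsto h\underline H_{w_0}$. For a partition $\lambda$ with at most $n$ parts, $w_\lambda:=w_0t_\lambda$ is longest in its double coset. So $\underline H_{w_\lambda}$ is the image of an element $\underline M^\lambda\in\mathcal M$. Let $P_0:=\{1,\dots,n\}$.

**2.1. Theorem** (Lusztig [Lu1], [Lu2]). *There are commuting $\mathcal H$-endomorphisms $E_1,\dots,E_n$ of $\mathcal M$ with $\underline M^\lambda=s_\lambda(E)M_{P_0}$. Here $s_\lambda(E)$ is obtained by substituting $E_r$ for the elementary symmetric function $e_r$.*

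We need these operators explicitly. For $I\subseteq P$ let $P^I$ arise from $P$ by adding $n$ to the elements of $I$, and put

$$\sigma(P,I):=\#\{(p,p')\in I\times(P\setminus I)\mid p<p'<p+n\}.$$

**2.2. Lemma.** $E_rM_P=\sum_{|I|=r}v^{\sigma(P,I)}M_{P^I}$.

*Proof:* The operator defined by the right hand side commutes with $\omega$. To treat $H_j$, write $p=j+an$ and $p'=j+1+bn$. Fix the other elements of $P$ and which of them move. Their contribution to $\sigma$ depends on the levels $a,b$ of the moved and unmoved elements, but not on which of the two has residue $j$.

Abbreviate $M_P$ by $m_\delta$, where $\delta=a-b$. If both or neither of $p,p'$ move, then $\delta$ is unchanged. If exactly one moves, we obtain, up to constant factors, the maps

$$m_{\pm\delta}\mapsto m_{\pm(\delta+1)}\ \ (\delta\ge1),\qquad m_{\pm\delta}\mapsto m_{\pm(\delta-1)}\ \ (\delta\ge2),$$
$$m_0\mapsto vm_1+m_{-1},\qquad (m_1,m_{-1})\mapsto(vm_0,m_0).$$

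Each of them commutes with $H_j$ by (2.1).

So the operator is $\mathcal H$-linear. Its value on $M_{P_0}$ is a $v^{-1}$-eigenvector of $H_1,\dots,H_{n-1}$. It is supported on the $W_f$-orbit of $w_{(1^r)}P_0$ and has coefficient $1$ at that configuration. These properties characterize $\underline M^{(1^r)}$, because $(1^r)$ is minuscule. ∎

## 3. Parabolic restriction

Let $W_J$ be finite and let $g$ be shortest in $W_Jg$. For $h\in\mathcal H$ write

$$H_gh=\sum_z\rho_{g,z}(h)H_z,\qquad\rho_{g,z}(h)\in\mathcal H_J,$$

where $z$ runs through the shortest coset representatives.

**3.1. Theorem** ([GH] Cor. 3.9). *For every $w\in W$ we have $\rho_{g,z}(\underline H_w)\in\sum_{y\in W_J}\mathcal L_+\underline H_y$.*

We recall the argument of Grojnowski and Haiman, since its geometry is used in §8. Varieties are over $\overline{\mathbb F}_p$, and sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$.

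*Proof:* Let $\mathcal F$ be the affine flag variety of $GL_n$ and $I$ the Iwahori subgroup. Let $LU$ be the parahoric subgroup of type $J$, with Levi factor $L$, and put $B:=I\cap L$. The orbit $LUz\subseteq\mathcal F$ is an affine bundle $\pi$ over $Y:=Lz\cong L/B$, whose fibers are the $U$-orbits. For a complex $\mathcal A$ on $\mathcal F$ put

$$r(\mathcal A):=\pi_!\big((g\mathcal A)|_{LUz}\big).\tag{3.1}$$

Over a field with $v^{-2}$ elements, $\underline H_w$ is the normalized trace function of the intersection complex $IC_w$ [KL]. Since $g$ is shortest, $IgI=UgI$. Thus $H_g\underline H_w$ is, up to a power of $v$, the sum of the $U$-translates of the trace function of $gIC_w$. Restricting to $Y$, we see that $\rho_{g,z}(\underline H_w)$ is the trace function of $r(IC_w)$, up to a power of $v$ which is independent of $w$.

Now $\pi$ is the attracting map for a cocharacter (involving loop rotation) with centralizer $L$. Hence $r(IC_w)$ is pure, by Braden's theorem [Br]. It is $B$-equivariant because $B\subseteq gIg^{-1}$. Therefore it is a direct sum of shifts of the $IC_y$, $y\in W_J$. By purity, the graded multiplicities are the coefficients in question, up to a common shift. ∎

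## 4. A Temperley–Lieb inequality

Consider the free $\mathcal L$-module on the words $e$ of length $N$ in the letters $\uparrow,\downarrow$. The Hecke algebra of $S_N$ acts on the right by

$$e\,\underline H_j=\begin{cases}0&\text{if }e_j=e_{j+1},\\ es_j+v\,e&\text{if }(e_j,e_{j+1})=(\uparrow,\downarrow),\\ es_j+v^{-1}e&\text{if }(e_j,e_{j+1})=(\downarrow,\uparrow).\end{cases}\tag{4.1}$$

The words with $a$ letters $\uparrow$ span the module induced from the character $\operatorname{sgn}$ of $S_a\times S_{N-a}$ ([So] §3). Here $e$ corresponds to $1\otimes H_d$, where $d$ is the shortest permutation moving the letters $\uparrow$ to the front. Let $\langle e|h|e\rangle$ be the coefficient of $e$ in $eh$.

The action factors through the Temperley–Lieb algebra. By Fan–Green [FG], the image of $\underline H_y$ in that algebra is zero unless $y$ avoids the pattern $321$. In that case it is the product of the $\underline H_j$ along a reduced word for $y$. These products are exactly the planar diagrams $D_y$, each occurring once. In particular,

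$$\langle e|\underline H_y|e\rangle\in\mathcal L_+.\tag{4.2}$$

Call a word *ballot* if each of its initial segments contains at least as many $\downarrow$ as $\uparrow$.

**4.1. Lemma.** *Let $f$ be ballot, let $e=\downarrow^mf$, and let $e'$ arise from $e$ by changing the first $m$ letters arbitrarily. Then*

$$\langle e|\underline H_y|e\rangle=\begin{cases}\langle e'|\underline H_y|e'\rangle&\text{if $y$ fixes }1,\dots,m,\\0&\text{otherwise.}\end{cases}$$

*Proof:* The first case is clear. Assume $\langle e|\underline H_y|e\rangle\ne0$. By (4.1), the diagram $D_y$ can be oriented such that both of its sides read $e$. An arc joining two points on the same side joins opposite letters, and it encloses only arcs of the same kind. So the segment of $e$ which it spans contains equally many $\uparrow$ and $\downarrow$.

But every segment of $e$ which starts at a position $i\le m$ contains more $\downarrow$ than $\uparrow$. Hence the first $m$ points on either side lie on through strands. By planarity, $D_y$ is the identity on these points. Therefore it is the diagram of a permutation of the last $N-m$ letters, and this permutation is $y$. ∎

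**4.2. Lemma.** *Let $y\ne1$. Then $\langle e|\underline H_y|e\rangle$ lies in $v\mathbb N[v]$ for $e=\uparrow^a\downarrow^b$ and in $v^{-1}\mathbb N[v^{-1}]$ for $e=\downarrow^a\uparrow^b$.*

*Proof:* The first word is $1\otimes1$, and $\underline H_y\in H_y+\sum_xv\mathbb Z[v]H_x$. This gives the first claim. The second follows because (4.1) is invariant under reversing all arrows and inverting $v$. ∎

## 5. The Kostka functions of a point

A *point* is a weakly decreasing vector $\gamma\in\mathbb Q^n$. We call the indices $1,\dots,n$ *rows*. Two rows $a,b$ are in the same *class* if $\gamma_a-\gamma_b\in\mathbb Z$.

Extend $\gamma$ to $\mathbb Z$ by $\gamma_{i+n}=\gamma_i+1$, and order $\mathbb Z$ by

$$i\prec j\iff\gamma_i<\gamma_j\ \text{ or }\ (\gamma_i=\gamma_j\text{ and }i<j).$$

An order preserving bijection $g_\gamma:(\mathbb Z,\prec)\to(\mathbb Z,<)$ lies in $W$. It is unique up to left multiplication by a power of $\omega$, and this choice will not matter.

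The images under $g_\gamma$ of the level sets of $\gamma$ are intervals, called *blocks*. Let $W_\gamma$ be the parabolic subgroup preserving all blocks. It is a product of symmetric groups, one for each class.

**5.1. Lemma.** *Each block contains one representative of every row of its class, and these appear in increasing order of the rows. For every partition $\mu$ with at most $n$ parts, $g_\gamma t_\mu$ is shortest in $W_\gamma g_\gamma t_\mu$.*

*Proof:* Let $a<b$ be rows with $\gamma_a+r=\gamma_b+s$. Then $r\le s$, so $a+nr<b+ns$. This proves the first claim. Since also $\mu_a\ge\mu_b$, we get $a+n(r-\mu_a)<b+n(s-\mu_b)$. Thus $(g_\gamma t_\mu)^{-1}$ is increasing on each block. ∎

From now on, fix partitions $\kappa\subseteq\mu$ with at most $n$ parts.

**Definition:** For a point $\gamma$ and $h\in\mathcal H$ put

$$K_\gamma(h):=\operatorname{sgn}\rho_{g_\gamma t_\kappa,\,g_\gamma t_\mu}(h)=\sum_{y\in W_\gamma}(-v)^{\ell(y)}\big\langle H_{g_\gamma t_\kappa}h,\ H_{yg_\gamma t_\mu}\big\rangle,\tag{5.1}$$

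where the $H_w$ are orthonormal.

This depends on $\gamma$ only through the order and the equalities among the $\gamma_i$, $i\in\mathbb Z$. By Theorem 3.1, $K_\gamma(\underline H_w)\in\mathcal L_+$.

Let $C$ be a class with $N$ rows. Let $e$ be a word of length $N$, whose letters we assign to these rows in increasing order. Choose $\varepsilon>0$ such that no $\gamma_i$ lies in $[\gamma_a-\varepsilon,\gamma_a)$ for $a\in C$. Let $\gamma^e$ arise from $\gamma$ by subtracting $\varepsilon$ in the rows marked $\uparrow$. If $\gamma^e$ is again a point, we call it a *splitting* of $\gamma$.

**5.2. Proposition.** *Let $\gamma^e$ be a splitting. Let $h'$ be obtained from $\rho_{g_\gamma t_\kappa,g_\gamma t_\mu}(h)$ by applying $\operatorname{sgn}$ to all factors of $\mathcal H_\gamma$ except the one belonging to $C$. Then $K_{\gamma^e}(h)=\langle e|h'|e\rangle$.*

*Proof:* We may take $g_{\gamma^e}=dg_\gamma$, where $d\in S_N\subseteq W_\gamma$ is the permutation attached to $e$ in §4. The group $W_{\gamma^e}$ arises from $W_\gamma$ by replacing $S_N$ with the corresponding $S_a\times S_{N-a}$. By Lemma 5.1,

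$$H_{dg_\gamma t_\kappa}=H_dH_{g_\gamma t_\kappa},\qquad H_{ydg_\gamma t_\mu}=H_{yd}H_{g_\gamma t_\mu}\quad(y\in W_{\gamma^e}).$$

Hence

$$K_{\gamma^e}(h)=\sum_{y\in W_{\gamma^e}}(-v)^{\ell(y)}\big\langle H_d\,\rho_{g_\gamma t_\kappa,g_\gamma t_\mu}(h),\ H_{yd}\big\rangle.$$

This is the diagonal coefficient at $1\otimes H_d$ in the induced sign module. ∎

**5.3. Theorem.** *Let $\gamma^e$ and $\gamma^{e'}$ be splittings of the same class, with $e,e'$ as in Lemma 4.1. Then for all $w\in W$*

$$K_{\gamma^{e'}}(\underline H_w)-K_{\gamma^e}(\underline H_w)\in\mathcal L_+.$$

*Proof:* By Theorem 3.1, $h'=\sum_yc_y\underline H_y$ with $c_y\in\mathcal L_+$. By Proposition 5.2 and Lemma 4.1, the difference is

$$\sum_yc_y\,\langle e'|\underline H_y|e'\rangle,\tag{5.2}$$

summed over those $y\in S_N$ which move one of $1,\dots,m$. Now apply (4.2). ∎

## 6. Ribbon tableaux

We encode a partition $\lambda$ by its set of beads $\{\lambda_a-a\mid1\le a\le n\}$. Adding a $k$-ribbon moves a bead from $p-k$ to a vacant position $p$. Twice the spin of the ribbon is the number $j$ of beads strictly between these positions.

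On the free module spanned by the $n$-subsets $B\subset\mathbb Z$, let $a_p$ perform this move and multiply by $v^j$. The result is zero if the move is impossible. Following Lam [La], put

$$V_r:=\sum_{p_1<\dots<p_r}a_{p_r}\cdots a_{p_1},\qquad\tilde V_r:=\sum_{p_1>\dots>p_r}a_{p_r}\cdots a_{p_1}.$$

The operator $V_r$ adds horizontal ribbon strips. So the spin generating function of the ribbon tableaux leading from $B$ to $B'$ is

$$G(B,B')=\sum_\alpha X^\alpha\,\langle\,\cdots V_{\alpha_2}V_{\alpha_1}B,\ B'\rangle.$$

For the shape $k\mu/k\kappa$ we denote it by $H^{(k)}_{\mu/\kappa}$. In this case the spins are integers. Indeed, beads of the same residue never overtake each other, so all beads end up in their original order, and the total number of jumps is even.

Since $a_p^2=0$, the product $\cdots(1+ua_2)(1+ua_1)\cdots$ is inverse to $\cdots(1-ua_1)(1-ua_2)\cdots$. Thus

$$\Big(\sum_ru^rV_r\Big)\Big(\sum_r(-u)^r\tilde V_r\Big)=1.\tag{6.1}$$

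The following identification is essentially contained in [LT] and [GH]. We prove it in order to fix the normalization.

**6.1. Proposition.** *Let $b\in\mathbb Z^n$ be strictly decreasing and $\gamma=b/k$. Then*

$$G(b+k\kappa,\ b+k\mu)=v^{\ell(w_0)}\sum_{l(\lambda)\le n}K_\gamma(\underline H_{w_\lambda})\,s_\lambda.$$

*Proof:* Put $\operatorname{val}(j):=k\gamma_{g_\gamma^{-1}(j)}$. This function is weakly increasing, its fibers are the blocks, and $\operatorname{val}(j+n)=\operatorname{val}(j)+k$.

Call a configuration $P$ *regular* if $\operatorname{val}$ is injective on it. Call it *reduced* if, in addition, within each class the elements of larger value occupy earlier places in their blocks. A regular $W_\gamma$-orbit is free and contains exactly one reduced $P$. By (2.1), $M_{yP}=H_yM_P$ for $y\in W_\gamma$. The map $P\mapsto\operatorname{val}(P)$ identifies the reduced configurations with the $n$-sets having the same residues modulo $k$ as $b$.

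Define a linear map $\theta$ by

$$\theta(M_{yP}):=(-v)^{\ell(y)}\operatorname{val}(P)\quad(P\text{ reduced}),\qquad\theta(M_P):=0\quad(P\text{ not regular}).$$

Then $\theta H_j=-v\theta$ for $s_j\in W_\gamma$. We claim that

$$\theta E_r=\tilde V_r\theta.\tag{6.2}$$

Both sides transform under $\mathcal H_\gamma$ by $\operatorname{sgn}$. The span of a non-regular orbit is generated by a $v^{-1}$-eigenvector of some $H_j$, so both sides kill it.

Now let $P$ be reduced and apply Lemma 2.2. Every regular $P^I$ is again reduced. For such $I$ and $(p,p')\in I\times(P\setminus I)$, the condition $p<p'<p+n$ is equivalent to $\operatorname{val}(p)<\operatorname{val}(p')<\operatorname{val}(p)+k$. So $\sigma(P,I)$ counts the jumps made when the beads $\operatorname{val}(I)$ are moved, the highest one first. This proves (6.2).

In particular, the $\tilde V_r$ commute on the image of $\theta$. By (6.1), the substitution $e_r\mapsto\tilde V_r$ sends $h_r$ to $V_r$. The Cauchy identity now shows that the coefficient of $s_\lambda$ in $G(B,B')$ is $\langle s_\lambda(\tilde V)B,B'\rangle$. It vanishes for $l(\lambda)>n$.

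Finally, let $P=g_\gamma t_\kappa P_0$ and $P'=g_\gamma t_\mu P_0$. By Lemma 5.1 these configurations are reduced, with values $b+k\kappa$ and $b+k\mu$. Since these vectors are strictly decreasing, $g_\gamma t_\kappa$ and all $yg_\gamma t_\mu$ with $y\in W_\gamma$ are longest in their cosets modulo $W_f$. Hence

$$H_{g_\gamma t_\kappa}\underline M^\lambda=v^{-\ell(w_0)}s_\lambda(E)M_P.$$

Moreover, the coefficient of $H_{yg_\gamma t_\mu}$ in the image of any $\xi\in\mathcal M$ is the coefficient of $M_{yP'}$ in $\xi$. So $v^{\ell(w_0)}K_\gamma(\underline H_{w_\lambda})$ is the coefficient of $\operatorname{val}(P')$ in $\theta(s_\lambda(E)M_P)$. The claim follows from (6.2). ∎

## 7. Monotonicity

Let $\gamma(k):=-(1,2,\dots,n)/k$. By Proposition 6.1, this point yields $H^{(k)}_{\mu/\kappa}$.

**7.1. Theorem.** *For all $k\ge1$ and $w\in W$ we have*

$$K_{\gamma(k+1)}(\underline H_w)-K_{\gamma(k)}(\underline H_w)\in\mathcal L_+.$$

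*In particular, for every skew shape $\mu/\kappa$, the difference $H^{(k+1)}_{\mu/\kappa}-H^{(k)}_{\mu/\kappa}$ is an $\mathbb N[t]$-linear combination of Schur functions.*

*Proof:* For $1\le p\le n+1$ define integers $\sigma_p(1)<\dots<\sigma_p(n)$ as follows. For $a\ge p$ put $\sigma_p(a):=a$. Let $\sigma_p(p-1),\sigma_p(p-2),\dots$ be the successive integers below $p$ which are not congruent to $p-1$ modulo $k+1$. Put

$$\gamma^{[p]}:=-\sigma_p/(k+1).$$

Then $\gamma^{[1]}=\gamma(k+1)$. At the other end, $\sigma_{n+1}$ extends to a strictly increasing function on $\mathbb Z$ with $\sigma(a+k)=\sigma(a)+k+1$. Thus $\gamma^{[n+1]}_{a+jn}=-\sigma(a-jk)/(k+1)$ is a strictly decreasing function of $a-jk$. The same is true for $\gamma(k)_{a+jn}$. Hence $K_{\gamma^{[n+1]}}=K_{\gamma(k)}$.

It remains to compare $\gamma^{[p]}$ and $\gamma^{[p-1]}$ for $2\le p\le n+1$. All congruences are modulo $k+1$. Let $C$ be the set of rows $a$ with $\sigma_p(a)\equiv p-2$ or $p-1$.

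The rows $a<p$ in $C$ form its *head*. They all have $\sigma_p(a)\equiv p-2$. Let $m$ be their number. The remaining rows form the *tail*

$$p+k-1,\quad p+k,\quad p+2k,\quad p+2k+1,\quad\dots$$

as far as these are at most $n$. Their residues are alternately $p-2$ and $p-1$. The sequence $\sigma_{p-1}$ arises from $\sigma_p$ by adding $1$ in the rows of the head.

Let $\gamma^\circ$ be the point obtained from $\gamma^{[p]}$ by adding $\varepsilon:=1/(k+1)$ in the rows with $\sigma_p(a)\equiv p-1$. Then $C$ is a class of $\gamma^\circ$. Let $f$ be the alternating word $\downarrow\uparrow\downarrow\uparrow\cdots$ of the length of the tail. We have

$$\gamma^{[p]}=(\gamma^\circ)^{\downarrow^mf},\qquad\gamma^{[p-1]}=(\gamma^\circ)^{\uparrow^mf}.\tag{7.1}$$

Since $f$ is ballot, Theorem 5.3 applies. ∎

**Remark:** By [LT], $K^{(k)}_{\lambda\mu}$ is a parabolic Kazhdan–Lusztig polynomial for the weights $k\mu+\rho$ and $k\lambda+\rho$ at level $k$. So the theorem compares Kazhdan–Lusztig polynomials which belong to different parabolic subgroups. Since $w$ is arbitrary, it also applies to the elements $\underline M^\lambda$ of [Kn] indexed by compositions.

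## 8. Submodules of Springer cohomology

We now lift these inequalities to modules. Let $\kappa=0$. Call a complex on a flag variety *split* if it is a direct sum of shifted intersection complexes of Schubert varieties. The shift $[1]$ corresponds to $v$.

For a point $\gamma$, let $r_\gamma$ be the functor (3.1) for $g=g_\gamma$ and $z=g_\gamma t_\mu$, translated back by $g_\gamma^{-1}$. This is hyperbolic localization for a cocharacter proportional to $\gamma$. Its target is the fixed component $Y_\gamma$ through $t_\mu\in\mathcal F$, a finite flag variety with base point $t_\mu$.

For a complex on $Y_\gamma$, let $\operatorname{mult}$ be the image of the map from its costalk to its stalk at the base point. This map is zero for $IC_y$ with $y\ne1$, for degree reasons. So for a split complex, $\operatorname{mult}$ is the multiplicity space of the skyscraper $\delta=IC_1$. Put

$$\mathbf K_\gamma:=\operatorname{mult}\circ\,r_\gamma.$$

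By §3, the graded dimension of $\mathbf K_\gamma(IC_w)$ is $K_\gamma(\underline H_w)$, up to a shift independent of $w$.

For a splitting $\gamma^e$, base change gives $r_{\gamma^e}=r^e\circ r_\gamma$, where $r^e$ is a hyperbolic localization on $Y_\gamma$. Put $\Phi^e:=\operatorname{mult}\circ\,r^e$, shifted such that $\Phi^e(\delta)=\mathbb C$ sits in degree $0$. Apply §3 and Proposition 5.2 to the finite flag variety. They show that $\Phi^e(IC_y)$ has graded dimension $\langle e|\underline H_y|e\rangle$ for $y\in S_N$, and that it vanishes for the other $y\in W_\gamma$.

Below, *natural* means compatible with morphisms of all degrees between split complexes.

**8.1. Lemma.** *For $e=\uparrow^a\downarrow^b$ there is a natural injection $\operatorname{mult}\to\Phi^e$. For $e=\downarrow^a\uparrow^b$ there is a natural surjection $\Phi^e\to\operatorname{mult}$.*

*Proof:* Let $y\ne1$. All morphisms between $\delta$ and $IC_y$, in either direction, have positive degree.

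In the first case, $\Phi^e(IC_y)$ lives in negative degrees, by Lemma 4.2. So the evaluation map $\operatorname{Ext}^*(\delta,\mathcal A)\to\Phi^e(\mathcal A)$ vanishes for $\mathcal A=IC_y$ and is bijective for $\mathcal A=\delta$. It therefore has the same kernel as the map from the costalk to the stalk. Its image is naturally $\operatorname{mult}(\mathcal A)$.

In the second case, $\Phi^e(IC_y)$ lives in positive degrees. The same argument applies to the map $\Phi^e(\mathcal A)\to\operatorname{Ext}^*(\mathcal A,\delta)^\vee$, whose target is the stalk. ∎

**8.2. Proposition.** *There is a natural homogeneous injection $\mathbf K_{\gamma^{[p]}}\to\mathbf K_{\gamma^{[p-1]}}$.*

*Proof:* Keep the notation of (7.1), with $e=\downarrow^mf$ and $e'=\uparrow^mf$. Lower the head of $\gamma^\circ$ by $\varepsilon/2$, and lower the tail rows marked $\uparrow$ by $\varepsilon$. This cuts $C$ into three classes. Let $\Phi$ be the corresponding functor on $Y_{\gamma^\circ}$.

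The new point is a splitting of $\gamma^{[p]}$ by a word $\uparrow^m\downarrow^b$. It is also order equivalent to a splitting of $\gamma^{[p-1]}$ by a word $\downarrow^m\uparrow^{b'}$. Lemma 8.1 therefore gives natural maps

$$\Phi^e\hookrightarrow\Phi\twoheadrightarrow\Phi^{e'}.\tag{8.1}$$

It suffices to show that the composition is injective on each $IC_y$. By Lemma 4.1, $\Phi^e(IC_y)=0$ unless $y$ permutes only the tail. In that case $IC_y$ is supported on the flag variety of the tail, where the three cocharacters act in the same way. So the three spaces in (8.1) have the same dimension, and both maps are bijective. Now compose with $r_{\gamma^\circ}$. ∎

Let $d:=|\mu|$. Let $\mathcal S$ be the direct image of the constant sheaf from the variety of lattice chains $\Lambda^0\subset\Lambda^1\subset\dots\subset\Lambda^d$, where $\Lambda^0$ is the standard lattice and all steps have length one. We pull $\mathcal S$ back from the affine Grassmannian to $\mathcal F$. We use the following facts from Springer theory.

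* Up to shift, $\mathcal S=\bigoplus_\lambda IC_{w_\lambda}\otimes S^\lambda$, where $S^\lambda$ is the Specht module. The stalk at $t_\mu$ is the cohomology $H^*(\mathcal B_\mu)$ of the Springer fiber of Jordan type $\mu$ [Lu1].
* The algebra $A:=\mathbb C[x_1,\dots,x_d]\rtimes S_d$ acts on $\mathcal S$, equivariantly for the diagonal torus $T$. Here $x_i$ is the Chern class of $\Lambda^i/\Lambda^{i-1}$ [Lu3].
* The dual of $H^*(\mathcal B_\mu)$ is generated over $\mathbb C[x]$ by its lowest component $S^\mu$ [BG], [Ka].
* Let $H_T^*=\mathbb C[y_1,\dots,y_n]$. Then $H^*_T(\mathcal B_\mu)$ embeds into the $H_T^*$-valued functions on the words $(a_1,\dots,a_d)$ of content $\mu$. The group $S_d$ permutes the letters, and $x_i$ acts by $y_{a_i}$ [GM].

Define the graded $A$-module

$$R^{(k)}_\mu:=\mathbf K_{\gamma(k)}(\mathcal S).$$

**8.3. Theorem.** *There is a chain of graded $A$-submodules*

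$$S^\mu=R^{(1)}_\mu\subseteq R^{(2)}_\mu\subseteq\dots\subseteq R^{(n)}_\mu=H^*(\mathcal B_\mu).$$

*The multiplicity of $S^\lambda$ in $R^{(k)}_\mu$, at distance $2j$ below the top degree, is the coefficient of $t^j$ in $K^{(k)}_{\lambda\mu}$.*

*Proof:* The injections come from Proposition 8.2, and the multiplicities from Proposition 6.1. For $k=n$ all classes are singletons, so $Y_{\gamma(n)}$ is a point. Its attracting set is an orbit of an Iwahori subgroup which fixes $\Lambda^0$. This orbit is an affine space on which $\mathcal S$ is constant. So $R^{(n)}_\mu$ is the stalk at $t_\mu$, up to shift. ∎

Next we deform these modules. Assume $k\le n$. Let $Z\subseteq T$ be the subtorus whose entries depend only on the row modulo $k$. Thus $H^*_Z=\mathbb C[z_1,\dots,z_k]$, with $y_a=z_c$ for $a\equiv c$. Let $\tilde R$ be defined like $R^{(k)}_\mu$, but using $Z$-equivariant stalks and costalks.

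Put $\nu:=\mu'$, and let $S_\nu\subseteq S_d$ be the Young subgroup with blocks of sizes $\nu_1,\nu_2,\dots$.

**8.4. Lemma.** *The $A[z]$-module $\tilde R$ is free over $\mathbb C[z]$, and $\tilde R/(z)=R^{(k)}_\mu$. Its $S_\nu$-antiinvariants have rank one. On them, the $r$-th power sum of the $x_i$ in the $j$-th block acts by $\sum_c\nu^c_jz_c^r$, with $\nu^c_j$ as in (1.3).*

*Proof:* Let $\gamma=\gamma(k)$. The torus $Z$ acts trivially on $Y_\gamma$. The equivariant complex $r_\gamma\mathcal S$ is pure, so it is a sum of shifted $IC_y$. Since the action is trivial, the equivariant map from costalk to stalk of $IC_y$ is the base change of the ordinary one. This proves the first claim.

Let $\mathcal S^\nu$ be the $S_\nu$-antiinvariant summand of $\mathcal S$. It involves only $\lambda\le\mu$, and it involves $\mu$ exactly once. Since $K^{(k)}_{\lambda\mu}=0$ unless $\lambda\ge\mu$, and $K^{(k)}_{\mu\mu}=1$, the antiinvariants of $\tilde R$ have rank one.

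The $S_\nu$-invariant polynomials act on $\mathcal S^\nu$. A point attracted to $t_\mu$ lies over a spherical orbit whose closure contains $t_\mu$. So the attracting set of $t_\mu$ meets the support of $\mathcal S^\nu$ only in its open stratum, where $\mathcal S^\nu$ is a shifted constant sheaf of rank one. The intersection contracts $Z$-equivariantly to $t_\mu$. Hence an invariant polynomial acts on the stalk of $r_\gamma\mathcal S^\nu$ by the same scalar as on the stalk of $\mathcal S^\nu$ at $t_\mu$.

An antiinvariant function on words is supported on words with distinct letters in each block. As the content is $\mu$, the $j$-th block then consists of the letters $1,\dots,\nu_j$. So the scalar is $\sum_{a\le\nu_j}y_a^r=\sum_c\nu^c_jz_c^r$. ∎

## 9. Fusion products

Let $\mathfrak g=\mathfrak{gl}_M$, and let $V(\nu)$ be the simple module with highest weight $\nu$. For distinct $z_1,\dots,z_k\in\mathbb C$, the tensor product of evaluation modules

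$$V(\nu^1)_{z_1}\otimes\dots\otimes V(\nu^k)_{z_k}\tag{9.1}$$

is a simple $\mathfrak g[\tau]$-module. The grading of $U(\mathfrak g[\tau])$ by degree in $\tau$, applied to the highest weight vector, defines a filtration of (9.1). The associated graded module is the *fusion product* $V(\nu^1)*\dots*V(\nu^k)$ of [FL].

**9.1. Theorem.** *Let $\nu$ be a partition with at most $M$ parts, let $k\ge1$, and define $\nu^1,\dots,\nu^k$ by (1.3).*

*i) The graded $\mathfrak g[\tau]$-module $F^{(k)}(\nu):=V(\nu^1)*\dots*V(\nu^k)$ is independent of the points $z_1,\dots,z_k$.*

*ii) The graded multiplicity of $V(\lambda')$ in $F^{(k)}(\nu)$ is $K^{(k)}_{\lambda\nu'}(t)$.*

*iii) There is a surjection $F^{(k+1)}(\nu)\to F^{(k)}(\nu)$ of graded $\mathfrak g[\tau]$-modules.*

*Proof:* Let $\mu=\nu'$ and choose $n>k$ with $n\ge l(\mu)$. Let $\tilde R^\vee$ be the $\mathbb C[z]$-dual of $\tilde R$. It is an $A$-module via the antiautomorphism which fixes the $x_i$ and inverts permutations. Put

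$$\tilde F:=\big((\mathbb C^M)^{\otimes d}\otimes\operatorname{sgn}\otimes\tilde R^\vee\big)^{S_d},$$

where $\xi\tau^r\in\mathfrak g[\tau]$ acts by $\sum_i\xi_{(i)}x_i^r$. We halve the cohomological degrees and let them start at $0$.

The module $\tilde F$ is graded and free over $\mathbb C[z]$. Let $F_z$ be its fiber at $z\in\mathbb C^k$. By Theorem 8.3, $V(\lambda')$ has graded multiplicity $K^{(k)}_{\lambda\mu}(t)$ in $F_0$. In particular, the component of degree zero is $V(\nu)$, and all other highest weights are lower. Let $u$ be the vector of weight $\nu$ and degree zero.

First we show that $u$ generates $F_0$. By Theorem 8.3, the dual of $R^{(k)}_\mu$ is a quotient of the dual of $H^*(\mathcal B_\mu)$. So it is generated over $\mathbb C[x]$ in degree zero.

Suppose $M\ge d$. Then this dual is, up to the sign twist, the space of weight $(1^d)$ in $F_0$, and the diagonal currents act on it through the $x_i$. This weight space generates $F_0$ over $\mathfrak g$. Hence $F_0=U(\mathfrak g[\tau])u=U(\mathfrak n^-[\tau])u$. For smaller $M$, the last equality is inherited by passing to the weights supported on the first $M$ coordinates.

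By Nakayama's lemma, $u$ generates $\tilde F$ over $U(\mathfrak g[\tau])\otimes\mathbb C[z]$. So $u$ generates every $F_z$. Moreover, the filtration of $F_z$ defined by $u$ is the one induced by the grading of $\tilde F$. By freeness,

$$\operatorname{gr}F_z\cong F_0.\tag{9.2}$$

Now let the $z_c$ be distinct. The vector $u$ is killed by $\mathfrak n^+[\tau]$. By Lemma 8.4, the diagonal currents act on it as they do on the highest weight vector of (9.1). So (9.1) is the simple quotient of $F_z$.

The $k$-quotient of $k\mu$ consists of the partitions $(\mu_c,\mu_{c+k},\dots)=(\nu^c)'$. Therefore $H^{(k)}_\mu(X;1)=\prod_cs_{(\nu^c)'}$, and $F_z$ has the same dimension as (9.1). Thus the two modules are isomorphic, and (9.2) gives *i)* and *ii)*. Assertion *iii)* follows by dualizing $R^{(k)}_\mu\subseteq R^{(k+1)}_\mu$. ∎

**Remark:** We have not proved the Feigin–Loktev conjecture for arbitrary tuples of weights. Nor do we obtain defining relations. In particular, we do not decide whether $F^{(k)}(\nu)$ is the local Weyl module truncated at $\tau^k$.

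## 10. A refinement

The proof of Theorem 7.1 gives more than (1.2). By Proposition 6.1, each intermediate point $\gamma^{[p]}$ yields a generating function of $(k+1)$-ribbon tableaux, namely

$$G_p:=G\big(-\sigma_p+(k+1)\kappa,\ -\sigma_p+(k+1)\mu\big).$$

Write $G\le G'$ if $G'-G$ has Schur coefficients in $\mathbb N[t]$.

**10.1. Corollary.** $H^{(k)}_{\mu/\kappa}=G_{n+1}\le G_n\le\dots\le G_1=H^{(k+1)}_{\mu/\kappa}$.

Formula (5.2) expresses each increment as a sum of positive terms. It runs over the Temperley–Lieb diagrams which are not the identity on the head.

For example, let $\mu=(3,2,1)$, $\kappa=0$, $n=3$ and $k=1$. The classes of $\gamma^{[3]},\gamma^{[2]},\gamma^{[1]}$ are $\{1,2,3\}$, then $\{1,2\},\{3\}$, and finally $\{1,3\},\{2\}$. We get

$$G_4=G_3=s_{321},\qquad G_2=G_3+t(s_{33}+s_{42}),\qquad G_1=G_2+ts_{411}+t^2s_{51}.$$

At $t=1$ these are $s_{321}$, $s_{32}s_1$ and $s_{31}s_2$. The next level is the Hall–Littlewood function

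$$H^{(3)}_{321}=G_1+t^2s_{42}+t^3s_{51}+t^4s_6.$$
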